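\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Mb}{\overline{M}_{0,b}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title{A lower bound for the degree of irrationality\\ of the Hurwitz schemes $\mathcal{H}_{g,d}$, $d\geq 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We show that, for fixed $d\geq7$ and large $g$, every curve through a very general point of the moduli space of $d$-gonal curves of genus $g$ has gonality at least $c\,g/(\log g)^3$, where $c>0$ depends only on $d$. The same bound holds for the degree of irrationality of every variety dominating the Hurwitz scheme $\cH_{g,d}$. The proof uses Bogomolov's inequality and an estimate for the number of fibres at which two families of covers can agree.
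\end{abstract}

\section*{Introduction}
A basic question about the Hurwitz scheme
\[
\cH_{g,d}=\{\text{simply branched covers } C\to\PP^1 \text{ of degree } d \text{ and genus } g\}/\sim
\]
is whether its general member can be written down in terms of free parameters. When this is impossible, one asks for the least degree of an algebraic function of the parameters that has to be adjoined. This is the least \emph{degree of irrationality} of a variety $Z$ dominating $\cH_{g,d}$, that is, the least degree of a generically finite rational map from such a $Z$ onto a projective space. It is bounded below by the \emph{covering gonality} of $\cH_{g,d}/\mathrm{PGL}(2)$, the least gonality of a curve through a very general point \cite{BDELU}.

The answer is $1$ for $d\leq5$, see \cite{AC}, and for finite lists of further pairs $(g,d)$ found by Gei\ss\ \cite{Ge}, Schreyer and Tanturri \cite{ST}, Keneshlou and Tanturri \cite{KT} and others. It is not $1$ when $\cH_{g,d}$ dominates a moduli space $\mathcal{M}_g$ of general type \cite{HM,F19}. Further results on the Kodaira dimension of Hurwitz spaces are in \cite{F,FM}. Such results do not measure the failure of unirationality, since a double cover of a projective space can be of general type. The problem of estimating measures of irrationality of moduli spaces of curves is raised in \cite{BDELU}. For $\mathcal{M}_g$, a linear lower bound on the \emph{genus} of a covering curve is obtained in \cite{CG}.

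Our main result (Theorem \ref{main}) is that, for every $d\geq7$ and all large $g$,
\[
\operatorname{cov.gon}\bigl(\cH_{g,d}/\mathrm{PGL}(2)\bigr)\ \geq\ c_d\,\frac{g}{(\log g)^3},\qquad c_d>0.
\]
Thus the degree of the algebraic function needed to describe the general $d$-gonal curve grows almost linearly in $g$, at least.

The proof compares two estimates for the genus of a curve $B$ through a very general point, in terms of a height $h$ that counts collisions of branch points. The first is $2g(B)-2\geq ch$ (Theorem \ref{genus}). It follows the outline of Harris and Mumford \cite{HM}, including a Reid--Tai computation. The role of their effective divisor is played by Bogomolov's inequality for the bundles which Castryck, Vermeulen and Zhao \cite{CVZ} attach to representations of $S_d$. For the standard representation, this expression and its boundary corrections occur in the study of the Maroni divisor \cite{Pa,GK}.

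The second estimate is responsible for the growth in $g$. It says that two different families of covers agree at no more than $O(h(\log g)^3/g)$ fibres (Proposition \ref{coincide}). We prove it by applying the determinant method \cite{BP} to local invariants of the branch points, and then the Hodge index theorem to a fibre product, as in Kulikov's work on Chisini's conjecture \cite{Ku}. The passage from such an estimate to gonality is in the spirit of Hwang and To \cite{HT}.

We work over $\CC$. We have not computed the constants, so no small case is decided. Nor do we determine the true order of growth: the branch morphism only gives an upper bound exponential in $g$.

Section \ref{prelim} fixes the notation. Sections \ref{secgenus} and \ref{secgon} treat the genus and the gonality of a covering curve respectively.

\section{Preliminaries}\label{prelim}
We fix $d\geq7$ and put $G=S_d$ and $b=2g+2d-2$. We always assume that $b$ is large in terms of $d$. The positive constants $c,C$, and those implied by $O(\cdot)$, depend only on $d$.

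\subsection{Covering families}
Let $X=\cH_{g,d}/\mathrm{PGL}(2)$. It is irreducible and birational to the $d$-gonal locus in $\mathcal{M}_g$. Over the configurations without automorphisms, the branch map $X\to M_{0,b}/S_b$ is a covering space, whose fibre consists of conjugacy classes of monodromy homomorphisms.

\begin{definition}
A covering family is a smooth projective family $Y\to T$ of irreducible curves, with a dominant map $Y\dashrightarrow X$ which sends the general fibre birationally onto its image. A general fibre $B$ is called a covering curve. The least gonality of a covering curve is the covering gonality of $X$.
\end{definition}

After cutting down and shrinking $T$, we may assume that $Y$ is smooth and $\dim Y=\dim X$. The generic point of $B$ maps into any dense open subset of $X$ prescribed in advance.

We shall freely replace $B$ by a finite cover $B'$, for instance to order the branch points $x_1,\dots,x_b$. Degrees and intersection numbers computed on a cover are always divided by its degree. At a point of $B'$ above $v\in B$, orders of vanishing are normalized so that a local parameter $t$ at $v$ has order $1$. In a sum over $v$, a term depending on the point above $v$ is averaged over these points, with weights proportional to the ramification indices.

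\subsection{Trees and heights}
The branch points define a family $P$ of stable $b$-pointed rational curves. Let $T_v$ be the dual tree of its fibre over $v$. Each edge $e$ has a length $m_e\in\mathbb{Q}_{>0}$, the order of the smoothing parameter of the node. Choose as \emph{root} a vertex all of whose branches carry at most $b/2$ points. There are at most two choices, and two only if an edge splits the points in halves. The \emph{cluster} of $e$ is the set of points beyond $e$, and $n_e\geq2$ is its cardinality. We set
\[
h_v=\sum_{e\in T_v}m_en_e,\qquad h=\sum_vh_v .
\]
Since $M_{0,b}$ is affine, $h>0$.

Let $L_i$ be the cotangent line bundle at $x_i$ and $\psi_i=-x_i^2$ its degree. Let $\partial$ be the boundary of $\Mb$. The standard relations on $\Mb$ (see \cite{ACG}) give
\begin{equation}\label{psi}
\Psi:=\sum_i\psi_i=\sum_{v,e}m_e\frac{n_e(b-n_e)}{b-1}\leq h,\qquad
\deg(K_{\Mb}+\partial)=\Psi-\sum_{v,e}m_e,
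\end{equation}
and, for distinct $i,j,k$,
\begin{equation}\label{dist}
\psi_i=\sum_v\bigl(\text{distance in $T_v$ from $x_i$ to the path joining $x_j$ and $x_k$}\bigr).
\end{equation}
In particular $\psi_i\geq0$, and a cross-ratio involving $x_i$ has degree at most $\psi_i$.

A loop around $v$ permutes the branch points by some $s_v\in S_b$, which acts on the fibre of $P$. The denominators of the $m_e$ divide the order of $s_v$. If $s_v$ is the identity on the component at one end of $e$ and has order $k$ on the component at the other end, then $m_e$ has denominator exactly $k$. Indeed, the smoothing parameter transforms as the product of the two tangent lines at the node.

\subsection{Two representations}\label{reps}
Let $V$ be an irreducible representation of $G$ of dimension $r>1$, and let $r\chi$ be the trace of a transposition. For the form $\frac1r\tr(AB)$ on $\operatorname{End}V$, each transposition $\tau$ gives a unit vector
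\[
\xi_\tau=(\tau-\chi)/\sqrt{1-\chi^2}.
\]
Write $\langle\xi_\tau,\xi_{\tau'}\rangle=-\alpha$ if $\tau,\tau'$ overlap in one letter, and $\langle\xi_\tau,\xi_{\tau'}\rangle=\beta$ if they are disjoint. By Schur's lemma $\sum\xi_\tau=0$, so
\begin{equation}\label{schur}
1-2(d-2)\alpha+\tbinom{d-2}{2}\beta=0 .
\end{equation}

Let $V_1$ be the standard representation. It has $\alpha=\frac{5-d}{4(d-2)}<0$. Let $V_2$ correspond to the partition $(m,d-m)$ with $m=\lceil d/2\rceil$. The representation $(m,m)$ of $S_{2m}$ restricts irreducibly to $(m,m-1)$, so $\sum_{i<2m}\xi_{(i,2m)}=0$ on it. Hence $V_2$ has $\alpha=\frac1{2m-2}>\frac1{2(d-2)}$. Neither partition is self-conjugate, so $V_1$ and $V_2$ are irreducible under $A_d$.

Given an edge $e$, let $\tau_1,\dots,\tau_{n_e}$ be the monodromies along standard loops in a disc enclosing its cluster. Let $G_e$ be the group they generate, and let a bar denote the average under conjugation by $G_e$. For $n_e\leq4$ put
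\[
W_e(V)=\Bigl|\sum_i\overline{\xi_{\tau_i}}\Bigr|^2,
\]
and add $\frac8{27}(1+\alpha)$ to this number if the cluster is an \emph{overlapping pair}, that is, if $n_e=2$ and $G_e\cong S_3$. For $n_e\geq5$ put $W_e(V)=0$.

These numbers are affine functions of $(\alpha,\beta)$. Since $d\geq7$, we can fix a weighted mean of the data of $V_1$ and $V_2$, with positive weights, for which
\[
\tfrac1{2(d-2)}<\alpha<0.101 .
\]
Then $\beta>0$ by \eqref{schur}. We write $W_e$ for the corresponding mean of $W_e(V_1)$ and $W_e(V_2)$.

An orbit of $G_e$ on $a\geq2$ letters supports $n'\geq a-1$ of the $\tau_i$. It contributes at least $n'^2(1-2(a-2)\alpha)/\binom a2$ to the square norm, and the cross terms between orbits are positive. This gives
\begin{equation}\label{table}
\begin{array}{ll}
n_e=2: & W_e=4 \text{ (equal)},\quad W_e=2+2\beta \text{ (disjoint)},\\
& W_e=\frac{44-64\alpha}{27}>1.39 \text{ (overlapping)};\\
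n_e=3: & W_e>0.89,\quad\text{and } W_e>2.39 \text{ if } G_e\cong S_3;\\
n_e=4: & W_e>0.63 .
\end{array}
\end{equation}

\section{The genus of a covering curve}\label{secgenus}
In this section $B$ is a covering curve, and we bound its genus below in terms of $h$.

\subsection{A semistable bundle}
Let $H$ be a diagonalizable endomorphism, with constant rational eigenvalues, of a vector bundle near a compact divisor $D$. To \emph{twist by $-HD$} means to replace each eigenbundle $\cV_\lambda$ by $\cV_\lambda(-\lambda D)$. Fractional divisors are understood on a Galois cover on which they become Cartier.

Let $V$ be $V_1$ or $V_2$, and let $\varphi:\widetilde C\to\PP^1$ be the Galois closure of a cover in $\cH_{g,d}$. Put $p_\tau=(1-\tau)/2$. Let $\cV_\epsilon$ be obtained from $V\otimes\cO_{\widetilde C}$ by twisting by $-(1-\epsilon)p_\tau R$ at every ramification point $R$, where $\tau$ is the inertia at $R$. Thus $\cV_0=\varphi^*E$ with $E=(\varphi_*\cO_{\widetilde C}\otimes V)^G$.

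\begin{lemma}\label{semistable}
For a general cover and $\epsilon=8r^2d!/b$, the bundle $\cV_\epsilon$ is semistable.
\end{lemma}
\begin{proof}
We first show that consecutive degrees in the splitting of $E$ differ by at most $1$. This is an argument of Grauert--M\"ulich type; compare \cite{LL}. Suppose there is a gap of at least $2$, and let $F\subset E$ be the sum of the summands above it. Let the $b$ branch points move. The bundle $E$ extends with a flat logarithmic connection, and $F$ extends because the cover is general. On a fibre, the second fundamental form of $F$ is a map
\[
\ker\Bigl(T_{\PP^1}\oplus\cO^{b}\to\textstyle\bigoplus_i\CC_{x_i}\Bigr)\longrightarrow F^\vee\otimes E/F .
\]
The source has $H^1=0$, so its summands have degree at least $-1$. Those of the target have degree at most $-2$. Hence $F$ is flat, contradicting the irreducibility of $V$.

The maximal destabilizing subsheaf of $\cV_\epsilon$ is Galois invariant. So it suffices to test the subsheaves $F_\epsilon\subset\cV_\epsilon$ induced by a $G$-invariant subbundle $0\neq F\subsetneq V\otimes\cO_{\widetilde C}$. We have
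\[
\deg F_\epsilon=\deg F-(1-\epsilon)\sum_R\rk(p_\tau|_{F(R)})=\epsilon\deg F+(1-\epsilon)\deg F_0 .
\]
The first step gives $\deg F_0\leq\rk(F)\,\mu(\cV_0)+r^2d!$, where $\mu$ is the slope.

The elements of $G$ preserving every fibre of $F$ form a normal subgroup. It does not contain $A_d$, so it is trivial. Therefore $\varphi$ and a general ratio of linear forms in the Pl\"ucker coordinates of $F$ map $\widetilde C$ birationally into $\PP^1\times\PP^1$. It follows that
\[
d!\,(b/4-1)+1=g(\widetilde C)\leq d!\cdot(-\deg F).
\]
Hence $\epsilon\deg F\leq-r^2d!$, and $\deg F_\epsilon\leq\rk(F)\,\mu(\cV_\epsilon)$.
\end{proof}

\subsection{Bogomolov's inequality}
After base change, the Galois closures over $B$ extend to a family of admissible $G$-covers $\varphi:\widetilde C\to P$, ramified along disjoint sections $R$. Let $C_0$ be a constant, to be fixed in Lemma \ref{local}. We call $v\in B$ \emph{exceptional} if the following hold:
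\begin{itemize}
\item at most $C_0$ points lie in clusters, and all $m_e$ lie in $[1/C_0,C_0]$;
\item the inertia groups of the sections $R$ meeting a given component over the root generate a proper, hence intransitive, subgroup of $G$.
\end{itemize}
Let $\nu$ be the number of exceptional points.

\begin{proposition}\label{bog}
We have $\Psi-\sum_{v,e}m_eW_e\geq4\nu-Ch/b$.
\end{proposition}
\begin{proof}
For a bundle of rank $r$ on a fibred surface put $\Delta=c_1^2/r-2\ch_2$. If the bundle is semistable on the generic fibre, then $\Delta\geq0$. Otherwise Bogomolov's theorem \cite[Theorem 7.3.3]{HL}, applied on a resolution, gives a subsheaf whose $c_1/\rk$ exceeds that of the bundle by a class in the positive cone, and such a class is positive on a fibre.

We extend $\cV_0$ over the surface $\widetilde C$. Suppose a trivial bundle is twisted by several $-H_aD_a$, where the $H_a$ commute wherever the $D_a$ meet. Performing the twists one at a time gives
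\begin{equation}\label{delta}
\Delta=-\sum_{a,a'}\tr(H_a^0H_{a'}^0)\,D_a\cdot D_{a'},
\end{equation}
where $H^0$ is the traceless part of $H$.

\emph{Clusters.} Let $F_e$ be the divisor on $P$ which is $m_e$ times the part of the fibre beyond $e$. Then $F_e^2=-m_e$, and $F_e\cdot F_{e'}=0$ for $e\neq e'$. Moreover $F_e\cdot x_i$ is $m_e$ if $x_i$ is in the cluster, and $0$ otherwise.

Twist $V\otimes\cO$ by $-p_\tau R$ along each $R$, and note that $R=\frac12\varphi^*x_i$ locally. For each $e$ with $n_e\leq4$, twist also by $-H_e\varphi^*F_e$. Here $H_e=\frac12\sum\overline{p_{\tau_i}}$ is defined on each connected component of $\varphi^*F_e$ by means of the conjugate of $G_e$ which stabilizes it. As $H_e$ lies in the image of the centre of $\CC[G_e]$, formula \eqref{delta} applies and gives
\[
\Delta=\frac{r(1-\chi^2)}{16}\Bigl(\Psi-\sum_{n_e\leq4}m_e\Bigl|\sum_i\overline{\xi_{\tau_i}}\Bigr|^2\Bigr).
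\]

\emph{Overlapping pairs.} Near such a cluster the three sheets involved are given by $x=z^3+u(t)z$. Put $F=\varphi^*F_e$. The roots $z_1,z_2,z_3$ generate $\cO(-F/3)$. The vectors
\[
\theta_1=(z_a)_a,\qquad \theta_2=\bigl(z_a^2-\tfrac13\textstyle\sum z_j^2\bigr)_a
\]
are equivariant sections of the two-dimensional representation of $S_3$. They vanish along $F/3$ and $2F/3$ respectively. Their determinant is proportional to $\prod_{a<a'}(z_a-z_{a'})$, which has divisor $F+\sum R$.

After the twist along the sections $R$, each copy of this representation is therefore $\cO(F/3)\theta_1\oplus\cO(2F/3)\theta_2$. On it $H_e=\frac12$, so it then becomes $\cO(-F/6)\theta_1\oplus\cO(F/6)\theta_2$. The twists for larger clusters only multiply the copies by powers of $t$. We replace each copy by $\cO\theta_1\oplus\cO\theta_2$, which preserves $c_1$ and lowers $\Delta$ by $m_e/18$. There are $r(1+\alpha)(1-\chi^2)/3$ copies, with $\alpha=\alpha(V)$. The resulting bundle $\cV$ thus has
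\begin{equation}\label{deltaV}
\Delta(\cV)=\frac{r(1-\chi^2)}{16}\Bigl(\Psi-\sum_{v,e}m_eW_e(V)\Bigr).
\end{equation}

\emph{Exceptional points.} If $v$ is exceptional and $V=V_1$, we omit the vertical modifications over $v$. This changes \eqref{deltaV} by $O(1)$. Let $\Gamma$ be the root component. On each component above it, let $\Pi\neq0$ be the projector onto the vectors fixed by the inertia groups of the sections $R$ meeting that component. We twist by $+\Pi\,\varphi^*\Gamma$. Since $\Pi p_\tau=0$, we have $\tr(\Pi^0p_\tau^0)=-\rk\Pi/r$. Also $\Gamma\cdot\sum x_i\geq b-C_0$, and $\Gamma^2=-\sum1/m_e=O(1)$, the sum being over the edges at the root. By \eqref{delta}, each exceptional point lowers \eqref{deltaV} by at least $cb$.

\emph{Conclusion.} Let $U\subset\cV|_R$ be the subbundle which is generically the image of $p_\tau V\otimes\cO(-R)$. Take the subsheaf of $\cV(\epsilon\sum R)$ with polar parts in the pullback of $U$. It is a vector bundle extending $\cV_\epsilon$, so its discriminant is non-negative by Lemma \ref{semistable}. This discriminant differs from $\Delta(\cV)$ by at most
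\[
C\epsilon\sum_R\bigl(|R^2|+|\deg U|+|\deg\cV|_R|\bigr).
\]
For $R$ above $x_i$, each term is $O(\psi_i+\nu+\sum m_e)$, where the last sum is over the clusters of size at most $4$ containing $x_i$. The total error is therefore $O(h/b+\nu)$. Taking the weighted mean of the inequalities for $V_1$ and $V_2$ gives
\[
\Psi-\sum_{v,e}m_eW_e\geq(cb-C)\nu-Ch/b. \qedhere
\]
\end{proof}

\subsection{The canonical class}
Since $B$ is a general fibre of $Y$, near $v\in B$ there are coordinates $(t,y)$ on $Y$ in which the map to $\Mb$ is holomorphic in $y$ and a root of $t$. A local generator of $K_{\Mb}+\partial$ then pulls back to a unit times $t^{a_v}\frac{dt}t\wedge dy$, for some $a_v\geq0$. As $K_Y|_B=K_B$, equation \eqref{psi} gives
\begin{equation}\label{hurwitz}
2g(B)-2=\Psi-\sum_{v,e}m_e+\sum_v(a_v-1).
\end{equation}

The permutation $s_v$ fixes the limit point in $\Mb$. Choose coordinates along the boundary stratum through that point which are eigenfunctions of $s_v$. Each pulls back to $t^\vartheta$ times a holomorphic function of $(t,y)$, where $\vartheta\in[0,1)$ is determined by the eigenvalue. Hence $a_v\geq\sum\vartheta$.

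Suppose $s_v$ acts on a component as a rotation of order $k\geq2$, with $o$ free orbits of special points and $f\leq2$ fixed special points. The corresponding summand $(\bigoplus T_p)/\mathfrak{sl}_2$ of the tangent space of the stratum consists of $o$ regular representations, minus the trivial character and $2-f$ faithful characters. Thus
\begin{equation}\label{age}
a_v\geq(k-1)\Bigl(\frac o2-\frac{2-f}k\Bigr)\geq\frac{ko+f}4-\frac52 .
\end{equation}
The same holds for a power $s_v^j$, with $ja_v$ in place of $a_v$.

For $\gamma\in[0.5,0.51]$ put
\[
c_e=(1-\gamma)\frac{n_e(b-n_e)}{b-1}-1+\gamma W_e,\qquad S_v=\sum_{e\in T_v}m_ec_e .
\]
By \eqref{table} we have $c_e\geq n_e/8$, so $S_v\geq h_v/8$.

\begin{lemma}\label{local}
There are $C_0$, $\gamma$ and $\eta>0$, depending only on $d$, with the following property. If $v$ is not exceptional, then either $a_v+S_v\geq1+\eta$, or $h_v=0$ and $a_v\geq1$.
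\end{lemma}
\begin{proof}
We may assume $a_v+S_v<2$. Write $s=s_v$. By \eqref{age}, a component on which $s^j$ induces a non-trivial automorphism has fewer than $8j+10$ special points. Since $s^2$ preserves the root, a bounded power of $s$ is the identity on it. A further bounded power is then the identity on the adjacent components. So the edges at the root have length bounded below, and $h_v<16$ shows that only boundedly many points lie in clusters. The root is therefore unique and has more than $18$ special points, so $s$ is the identity on it. In particular $s$ has bounded order.

It follows that the clusters, their lengths and the action of $s$ on them range over a finite set, independent of $b$ and $\gamma$. We choose $C_0$ accordingly. If there are no edges, then $s=1$ and $a_v\geq1$.

Otherwise, let $e$ be an edge at the root. Let $\Gamma_e$ be the component at its other end, and let $k$ be the order of $s$ on $\Gamma_e$. Write $m_e=j/k$ in lowest terms. We first replace every $c_{e'}$ by its value $c^0_{e'}=n_{e'}/2-1+W_{e'}/2$ at $\gamma=\frac12$, $b=\infty$. We claim that the bound \eqref{age}, added to $\sum m_{e'}c^0_{e'}$, exceeds $1$, unless $e$ is a pair of equal transpositions with $m_e=\frac12$. By \eqref{table}, $c^0$ exceeds $0.695$, $0.945$ and $1.315$ for clusters of size $2$, $3$ and at least $4$ respectively.

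\emph{Suppose $n_e\leq3$ and the cluster contains no smaller one.} The monodromy around $v$ is supported in discs around the clusters, and it preserves the monodromy homomorphism of the cover up to conjugation by some $\sigma\in G$. This $\sigma$ centralizes the monodromy group outside the discs. That group is $G$ because $v$ is not exceptional, so $\sigma=1$. The $k$-th power of the monodromy consists of $j$ full twists of our disc. Hence $(\tau_1\cdots\tau_{n_e})^j$ is central in $G_e$.
\begin{itemize}
\item For an overlapping pair, $3\mid j$. So $m_e\geq\frac32$ and $m_ec_e^0>1$.
\item If $n_e=3$ and $G_e$ is $S_4$ or $S_3\times S_2$, then $4\mid j$ or $3\mid j$. So $m_e\geq\frac43$ and $m_ec_e^0>1$.
\item If $n_e=3$ and $G_e\cong S_3$, then $2\mid j$. So $m_e\geq\frac23$, and $c_e^0>1.69$.
\item If $G_e$ is abelian, points permuted by $s$ have equal transpositions. For $k=1$ we have $m_e\geq1$ and $c^0_e\geq1+\beta$. For $n_e=3$ and $k=2$ or $3$ we have $c_e^0\geq3$ or $c_e^0=5$ respectively. For $n_e=k=2$ we have $c_e^0=2$, which leaves only the stated exception.
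\end{itemize}

\emph{Suppose $n_e=3$ and the cluster contains a pair.} Then $k=1$, and the sum exceeds $0.945+\frac12\cdot0.695>1$.

\emph{Suppose $n_e\geq4$.} If $k=1$, then $m_ec_e^0>1$. Otherwise we apply \eqref{age} to $\Gamma_e$, where $f\geq1$.
\begin{itemize}
\item Let $k=2$ and $o=f=1$. The cluster consists of two conjugate clusters. If $n_e\geq6$, then $m_ec_e^0\geq1$ and these two add a positive amount. If $n_e=4$, they are pairs of length at least $\frac14$, and the sum exceeds $\frac12(1.315+0.695)>1$.
\item In the other cases with $k=2$, we have $a_v\geq\frac12$ and $m_ec_e^0>0.65$.
\item Let $k=3$ and $o=f=1$. Then $a_v\geq\frac13$ and $n_e\geq6$, so $m_ec_e^0\geq\frac23$. The three smaller clusters add a positive amount.
\item In the other cases with $k=3$, and for $k\geq5$, we have $a_v\geq1$.
\item If $k=4$, then $a_v\geq\frac34$ and $m_ec^0_e>0.32$.
\end{itemize}

This proves the claim. Only finitely many cases occur, so the strict inequalities persist, with a uniform margin, for some $\gamma>\frac12$ and all large $b$. In the excepted case, $m_ec_e=\frac12+\gamma-O(1/b)$ also exceeds $1$ by a fixed amount.
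\end{proof}

\begin{theorem}\label{genus}
Every covering curve satisfies $2g(B)-2\geq ch$.
\end{theorem}
\begin{proof}
By \eqref{psi}, \eqref{hurwitz} and Proposition \ref{bog},
\begin{align*}
2g(B)-2&=\gamma\Bigl(\Psi-\sum_{v,e}m_eW_e\Bigr)+\sum_v(a_v+S_v-1)\\
&\geq2\nu-Ch/b+\sum_v(a_v+S_v-1).
\end{align*}
If $v$ is not exceptional, its term is at least $\frac\eta{1+\eta}S_v$ by Lemma \ref{local}. If $v$ is exceptional, its term plus $2$ is at least $S_v$. Since $\sum S_v\geq h/8$, the result follows.
\end{proof}

\begin{remark}
Disjoint pairs require $\beta>0$, that is, $\alpha>\frac1{2(d-2)}$. Overlapping pairs require $\alpha<\frac18$. These conditions are compatible exactly when $d\geq7$.
\end{remark}

\section{The gonality of a covering curve}\label{secgon}
In this section we bound the ramification of a pencil on a covering curve $B$ in terms of $h$.

\subsection{Local invariants of the branch points}
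Send $x_i$ to infinity, and let $u_j$, $j\neq i$, be the coordinates of the other points, translated so that $\sum u_j=0$. The $u_j$ are sections of $L_i$ on $\Mb$: up to sign, $u_j-u_k$ is the value at $x_i$ of the differential with residues $1$ and $-1$ at $x_j$ and $x_k$ \cite{Ka}. Let $\cS_D$ be the space of symmetric forms of degree $D$ in $b-1$ variables. Evaluation gives an $S_b$-equivariant map
\begin{equation}\label{ev}
\cS_D\otimes\cO_{\Mb}\longrightarrow\bigoplus_{i=1}^bL_i^{D},
\end{equation}
which we regard as a matrix with one row for each branch point.

\begin{lemma}\label{rank}
For some $D=O((\log b)^3)$, the map \eqref{ev} is generically surjective.
\end{lemma}
\begin{proof}
Put $\ell=\lceil\log_2b\rceil+2$, $q=\lfloor b/\ell\rfloor$ and $D_0=\ell(\ell+1)$. Take a stable curve with $q$ tails, each carrying $\ell$ general points, and pick one point $x_i$ on each tail. Its vector $(u_j)$ is a general point of the $(\ell-1)$-dimensional space on which $b-\ell$ given coordinates coincide and the sum is zero.

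The power sums $P_2,\dots,P_\ell$ are algebraically independent on that space, by the Vandermonde determinant. For each $J\subset\{3,\dots,\ell\}$, multiply $\prod_{k\in J}P_k^2$ by the power of $P_2$ which brings it to degree $D_0$. This gives $2^{\ell-2}\geq b$ independent forms. So the $q$ chosen rows are independent in degree $D_0$.

By symmetry, any $q$ rows are independent in degree $D_0$ at a general point of $M_{0,b}$. A product of $2\ell$ such forms can then vanish on all rows but a prescribed one. We take $D=2\ell D_0$.
\end{proof}

We fix this $D$. Call $v\in B$ \emph{good} if, in some coordinate on $\PP^1$ defined over $\CC((t))$, at least $0.98b$ of the branch points are alone in their residue class modulo $t$. We call these points \emph{free}. They are rational over $\CC((t))$. In the trivialization of $L_i$ given by the coordinate, their rows have entries in $\CC[[t]]$.

\begin{lemma}\label{good}
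All but $O(Dh/b)$ points of $B$ are good.
\end{lemma}
\begin{proof}
A non-zero maximal minor of \eqref{ev} on $B$ has degree $D\Psi\leq Dh$. Consider a cycle of $s_v$ of length $l$. On the sum of the corresponding $L_i^D$, the local Galois group has an eigenbasis whose eigenvalues are the $l$ distinct $l$-th roots of one number. The columns of the matrix are invariant, so in this basis the $l$ rows vanish to orders at least $0,\frac1l,\dots,\frac{l-1}l$. The minor thus vanishes at $v$ to order at least a quarter of the number of points moved by $s_v$.

Apart from $O(Dh/b)$ points $v$, we may therefore assume that $s_v$ moves at most $b/200$ points and that $h_v\leq b/200$. The tree of the points fixed by $s_v$ has integral lengths and height at most $h_v$. Its root defines a coordinate over $\CC((t))$, in which at most $h_v$ of these points share a residue class with another of them. At most $b/200$ more share a class with a point moved by $s_v$. So $v$ is good.
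\end{proof}

\subsection{Coincidences of two families}
Let $\pi_1,\pi_2:\widetilde B\to B$ be distinct non-constant maps from a smooth irreducible curve. A \emph{coincidence} is a point of $\widetilde B$ at which both maps are unramified and take the same good value.

\begin{proposition}\label{coincide}
The number of coincidences is $O(D\tilde h/b)$, where $\tilde h=(\deg\pi_1+\deg\pi_2)h$.
\end{proposition}
\begin{proof}
We now normalize degrees and orders with respect to $\widetilde B$. Over it we have two families of covers $C_1\to P_1$ and $C_2\to P_2$, with branch points $x_i$ and $y_j$. Their generic members are not isomorphic, since $B$ is birational to its image in $X$. The degrees of their $2b$ cotangent lines add up to at most $\tilde h$.

At a coincidence $v$, the second family is the pullback of the first by an automorphism of $\CC[[t]]$. This gives a bijection $\sigma_v$ between their free points. Corresponding points have the same coordinate, and the same row in \eqref{ev}, modulo $t$.

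\emph{Step 1: matching the branch points.} By Lemma \ref{rank}, the rows of each family are $b$ linearly independent points in a projective space over the function field. Define a partial bijection $\phi$ by putting $\phi(i)=j$ when the points attached to $x_i$ and $y_j$ are equal. A linearly independent set is cut out by quadrics, so the union of our two sets imposes independent conditions on cubics.

Consider the matrix of cubics whose rows are indexed by all the $x_i$, and by the $y_j$ with $j$ outside the image of $\phi$. It has a non-zero maximal minor, of degree at most $3D\tilde h$. For a coincidence $v$ put
\[
M_v=\{i:\ x_i \text{ is free, } \phi(i) \text{ is defined, and } \phi(i)=\sigma_v(i)\}.
\]
Let $x_i$ be free with $i\notin M_v$, and put $j=\sigma_v(i)$. If $j$ is outside the image of $\phi$, the rows of $x_i$ and $y_j$ agree modulo $t$. Otherwise $j=\phi(i')$ with $i'\neq i$. For all but $0.02b$ values of $i$ the point $x_{i'}$ is free, and then the rows of $x_i$ and $x_{i'}$ are dependent modulo $t$.

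If $|M_v|<0.9b$, we obtain at least $0.06b$ pairs of rows which are dependent modulo $t$. Each row occurs in at most two of them, so at least $b/50$ pairs are disjoint. The minor then vanishes at $v$ to order at least $b/50$. There are at most $150D\tilde h/b$ such coincidences.

It remains to bound the number $N$ of coincidences with $|M_v|\geq0.9b$. From now on $v$ runs over these. We may assume $N\geq4\tilde h/b$.

\emph{Step 2: identifying the target lines.} There are at least $Nb^4/2$ pairs $(v,Q)$ with $Q$ an ordered quadruple of distinct indices in $M_v$. For each of them, the cross-ratios of $Q$ and $\phi(Q)$ agree modulo $t$ at $v$. If these two functions are not identical, they agree at no more points than the sum of their degrees. By \eqref{dist}, this accounts for at most $b^3\til
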